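\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\ddb}{\partial\bar\partial}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem'}{Theorem}

\begin{document}

\title{Convergent expansions for degenerating hyperbolic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hyperbolic metric of a plumbed Riemann surface is given by convergent power series in the plumbing parameters $t_k$, their conjugates and $1/\log|t_k|$. The series converge on a polydisc whose radius is independent of the surface, and the logarithmic terms allowed in the Melrose-Zhu expansion do not occur. Consequences include a convergent expansion for a Weil-Petersson potential and an analytic relation between plumbing and Fenchel-Nielsen coordinates.
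\end{abstract}

\section{Introduction}

A hyperbolic surface near the boundary of moduli space has two descriptions. The geometric description is by the lengths $\ell_k$ of the short geodesics. The complex analytic description begins with a surface $R$ having $n$ pairs of cusps and joins each pair by a relation $zw=t_k$ to obtain a surface $R_t$. Passing between the descriptions requires the hyperbolic metric of $R_t$ as a function of $t$. We write $\tau_k=(-\log|t_k|)^{-1}$ and $\|\tau\|=\max_k\tau_k$.

S. Wolpert approximated the metric with an error of order $\tau^2$ by grafting the metrics of annuli to the metric of $R$ \cite{Wlhyp}. K. Obitsu and Wolpert identified the term of order $\tau^2$ in terms of the Eisenstein series $E(\zeta;2)$ \cite{OW}. Their remainder has order $\tau^3$, with a constant depending on an injectivity radius of $R$. R. Melrose and X. Zhu then obtained an asymptotic expansion to all orders, first for one node and later for the universal curve \cite{MZ1,MZ2}. Their expansion is {\em log-smooth}: a power of $\tau$ may be accompanied by powers of $\log\tau$. They observe that the real analyticity of $\ell$ in $\tau$, asserted by M. Wolf and Wolpert \cite{WW}, would exclude logarithms for the length, and they report an error in the argument for that assertion. These works leave open whether logarithms occur and whether the expansion converges. An asymptotic expansion in $\tau$ also does not detect terms of size $|t|$.

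We show that there are no logarithms and that the expansion converges. With the terms in $t$ and $\bar t$ included it gives the metric exactly. Let $ds^2$ be the hyperbolic metric of $R$ and $\Omega$ the complement in $R$ of the cusp neighborhoods $\{|z|<e^{-9}\}$.

\begin{theorem'}
There are absolute positive constants $r$ and $C$ as follows. For each $R$, each pairing of cusps and $\|\tau\|<r$, the hyperbolic metric of $R_t$ is $e^{2u}ds^2$ on $\Omega$. On the $k^{th}$ collar, joining the cusps $p$ and $q$, it is
\[
\Bigl(\frac{\lambda_k}{\sin(\lambda_k\log|Z|)}\Bigl|\frac{dZ}{Z}\Bigr|\Bigr)^2,\qquad \lambda_k=\frac{\ell_k}{2\pi},\quad Z=z\,e^{h_p(z)-h_q(w)+h_q(0)},
\]
for functions $h_p,h_q$ holomorphic on the disc of radius $e^{-8}$. The quantities $u$, $h_p$ and $\ell_k$ are power series in $(\tau,t,\bar t)$, convergent on the polydisc of radius $r$. The homogeneous parts of degree $m$ are bounded by $C(\|\tau\|/r)^m$. The quantities $u$ and $h_p$ are also convergent power series in $(\ell_1^2,\dots,\ell_n^2,t,\bar t)$.
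\end{theorem'}

The constants do not depend on the genus, the number of nodes or the injectivity radius; we do not compute their values. A recursion beginning with the Eisenstein series determines all the terms independent of $t$ and $\bar t$. For example
\[
-\log|t_k|=\frac{2\pi^2}{\ell_k}+\frac{\pi}{3}\sum_j\Phi_{jk}\ell_j^2+O(\|\ell\|^4),
\]
where $\Phi_{jk}$ is the scattering matrix of $R$ at $2$, summed over the cusps of the $j^{th}$ and $k^{th}$ pairs. The variables $t,\bar t$ cannot be omitted. For every $R$ with one pair of cusps the metric fails to be real analytic in $\tau$, and for the punctured torus the length also fails to be real analytic (Theorem \ref{small}).

A first application is to the Weil-Petersson (WP) metric on the Deligne-Mumford moduli space $\Mbar$. H. Masur found the leading behavior \cite{Ms}, and the Takhtajan-Zograf (TZ) metric was identified in \cite{OW} as the first correction parallel to the boundary. R. Mazzeo and J. Swoboda \cite{MS} and Melrose and Zhu \cite{MZ2} obtained complete asymptotic expansions, again allowing logarithms. Let $s$ be a holomorphic coordinate for the deformations $R_s$ of $R$. Let $\hat\tau_k$ be the quantity $\tau_k$ with $|t_k|$ measured relative to the cusp coordinates of $R_s$.

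\begin{theorem'}
Near each boundary point of $\Mbar$ the WP K\"ahler form is $\omega_{WP}(R_s)+\frac i2\ddb\cK$, for $\cK$ a convergent power series in $(s,\bar s,\hat\tau,t,\bar t)$ with
\[
\cK=2\pi^3\sum_k\hat\tau_k+\frac{4\pi^8}{3}\sum_{j,k}\Phi_{jk}(s)\,\hat\tau_j^2\hat\tau_k^2+O(\|\hat\tau\|^6).
\]
\end{theorem'}

The first sum accounts for the terms of Masur and Obitsu-Wolpert.

A second application is to Fenchel-Nielsen coordinates. For $\vartheta_k$ the twist angles, the plumbing coordinates are convergent power series in $\ell_k^2$, $\exp(-2\pi^2/\ell_k\pm i\vartheta_k)$ and the remaining lengths and twists (Theorem \ref{fn}). It follows that the map to moduli space from a box of bounded lengths and twist angles is definable in the o-minimal structure $\mathbb R_{an,\exp}$ of \cite{DM}. The result is a counterpart of the theorem of Y. Peterzil and S. Starchenko for abelian varieties \cite{PS}.

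Related analyticity results are known in other settings. Wolf obtained a real analytic description of degeneration by harmonic maps, which are not conformal \cite{Wf}. C. Judge showed that hyperbolic cone metrics in a conformal class are real analytic in the cone angle \cite{Ju}; see also \cite{KW}. In the physics literature, series for the length and the WP potential are derived from a conjectural semiclassical limit of Liouville theory \cite{ZZ,HJP,HMN}. The saddle point equation of those works corresponds to (\ref{close}) below.

Our method is to use a family of exact solutions on each collar and to match them on an overlap with exact solutions on $\Omega$, as in the alternating method of H. A. Schwarz. We treat $\ell_k^2$, $t_k$ and $\bar t_k$ as independent parameters. The matching problem is then regular, and the logarithm of $|t_k|$ enters only through one scalar equation for each collar.

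\section{The plumbing family and the collar metrics}

Let $R$ be a finite union of Riemann surfaces with complete finite area hyperbolic metric $ds^2$ and Laplacian $D$. A metric $e^{2u}ds^2$ has curvature $-1$ exactly when
\begin{equation}\label{curv}
Du=e^{2u}-1.
\end{equation}
For a cusp of width one at infinity in the upper half-plane $\mathbb H$ with coordinate $\zeta$, the cusp coordinate is $z=e^{2\pi i\zeta}=e^{-y+i\theta}$. Thus $y=2\pi\Im\zeta$ and $ds^2=y^{-2}(dy^2+d\theta^2)$. The regions $\{y>2\pi\}$ are embedded and mutually disjoint. We write $\Omega_c$ for the complement of all the regions $\{y>c\}$, so that $\Omega=\Omega_9$. The annuli $\{8\le y\le9\}$ are the {\em bands}. Restriction to the circles $\{y=c\}$ is denoted by $|_c$.

Select $n$ disjoint pairs of cusps $(p_k,q_k)$; other cusps may remain unpaired. For $0<|t_k|<e^{-20}$ set $L_k=-\log|t_k|$ and $\tau_k=1/L_k$. The surface $R_t$ is formed by deleting $\{y\ge L_k-7\}$ at $p_k$ and $q_k$ and identifying the two annuli $\{7<y<L_k-7\}$ by $zw=t_k$. The $k^{th}$ {\em collar} is $\{8\le y\le L_k-8\}$, and it meets $\Omega$ in two bands. We write $ds_{hyp}^2$ for the hyperbolic metric of $R_t$ and $\ell_k$ for the length of the geodesic homotopic to the collar. The value $t_k=0$ is allowed; the two cusps are then retained and $\tau_k=\ell_k=0$. Tuples always have the maximum norm, and $\ell^2=(\ell_1^2,\dots,\ell_n^2)$. Note that $\|t\|\le\|\tau\|$.

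\begin{definition}
A map between real Banach spaces, defined near the origin, is {\em analytic} if it extends to a bounded holomorphic map of complexifications on a ball about the origin. It is {\em uniformly analytic} if the radius and the bound are absolute constants.
\end{definition}

For a function of $(\tau,t)\in\mathbb R^n\times\mathbb C^n$, complexification makes $\tau,t,\bar t$ independent complex variables and the ball is a polydisc. For radius $r$ and bound $C$ the function is given by a power series on the polydisc. By Cauchy's estimate the homogeneous part of degree $m$ is bounded by $C(\|(\tau,t)\|/r)^m$.

We now introduce the collar metrics. Let $\mathcal X$ be the real Banach space of tuples $h=(h_p)$, indexed by all the cusps, where
\[
h_p=\sum_{m\ge0}c_mz^m,\qquad c_0\in\mathbb R,\qquad \|h_p\|=\sum_{m\ge0}(1+m)|c_m|e^{-8m}.
\]
Write $b_p=h_p(0)$, $f_p=h_p-b_p$ and $\beta_k=b_{p_k}+b_{q_k}$. We assume $\|h\|\le\frac14$. Let $a\in\mathbb R^n$ be a further small parameter and set
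\[
\sigma(x)=\log\frac{\sqrt x}{\sin\sqrt x}=\frac x6+\frac{x^2}{180}+\cdots,\qquad |x|<\pi^2.
\]
For a cusp $p$ of the $k^{th}$ pair, with partner $q$, define on the band at $p$
\begin{equation}\label{N}
\begin{gathered}
H_p=h_p(z)-f_q(t_k/z),\qquad J_p=1+zH_p',\qquad Y_p=y-\Re H_p,\\
N_p=\log|J_p|-\log(Y_p/y)+\sigma(a_kY_p^2).
\end{gathered}
\end{equation}
For an unpaired cusp use the same formulas with $a_k$ and $t_k$ replaced by zero. The function $Z_p=ze^{H_p}$ satisfies $dZ_p/Z_p=J_p\,dz/z$ and $Y_p=-\log|Z_p|$. Therefore
\begin{equation}\label{collar}
e^{2N_p}ds^2=\Bigl(\frac{\lambda_k}{\sin\lambda_kY_p}\Bigl|\frac{dZ_p}{Z_p}\Bigr|\Bigr)^2,\qquad \lambda_k^2=a_k,
\end{equation}
where the quotient is read as $1/Y_p$ for $a_k=0$. The metric is the pullback of the hyperbolic metric of an annulus, a cusp or a cone, according as $a_k$ is positive, zero or negative. In particular $N_p$ solves (\ref{curv}).

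The function $N_p$ vanishes for $(a,h)=0$. Its part of degree one in $(a,h)$ is
\begin{equation}\label{lin}
\tfrac16a_ky^2+\cL H_p,\qquad\mbox{where }\ \cL H=\Re(zH'+H/y).
\end{equation}
For each integer $m$ the function $\cL(cz^m)=(m+1/y)\Re(cz^m)$ is annihilated by $D-2$. Let $\mathcal W$ be the space of tuples, indexed by the cusps, of real functions of $\theta$ with absolutely convergent Fourier series. With the $\ell^1$-norm for Fourier coefficients it is a Banach algebra.

\begin{lemma}\label{band}
The maps $(a,t,h)\mapsto N|_8$ and $(a,t,h)\mapsto N|_9$ are uniformly analytic with values in $\mathcal W$. The map $h\mapsto\cL h|_8$ is an isomorphism from $\mathcal X$ to $\mathcal W$ with $\frac18\|h\|\le\|\cL h|_8\|\le\|h\|$. Furthermore
\begin{equation}\label{decay}
\sup_{y=9}|\cL h|\le\tfrac89\sup_{y=8}|\cL h|.
\end{equation}
\end{lemma}
\begin{proof}
On the two circles $|z|$ and $|w|=|t_k/z|$ are at most $e^{-8}$. The Fourier series of $h_p(z)$, $zf_p'(z)$, $f_q(w)$ and $wf_q'(w)$ thus have norm at most $\|h\|$. They are linear in $h$ and holomorphic in $t_k$, and their conjugates are holomorphic in $\bar t_k$. The function $N_p$ is obtained from these and $a_k$ by sums, products and substitution in the series for $\log(1+x)$ and $\sigma(x)$. The first statement follows. The second follows from $\|\cL h_p|_8\|=\sum(m+\frac18)|c_m|e^{-8m}$. Finally $\cL h_p$ and $1/y$ are annihilated by $D-2$ on $\{y>8\}$ and vanish at infinity. The maximum principle gives (\ref{decay}).
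\end{proof}

\section{The convergent expansion}

We use the implicit function theorem in the following standard form.

\begin{lemma}\label{ift}
Let $F(x,\xi)$ be uniformly analytic with $F(0,0)=0$, and suppose $A=\partial_\xi F(0,0)$ has an inverse bounded by an absolute constant. For $x$ and $\xi$ in suitable balls of absolute radii, the equation $F=0$ has a unique solution $\xi(x)$, and the solution is uniformly analytic.
\end{lemma}
\begin{proof}
By Cauchy's estimates there is an absolute $r_1$ such that the map $\xi\mapsto\xi-A^{-1}F(x,\xi)$ has derivative of norm at most $\frac12$ for $\|x\|,\|\xi\|\le r_1$. There is an absolute $r_2\le r_1$ such that the map moves the origin by at most $r_1/2$ for $\|x\|\le r_2$. It is then a contraction of the ball of radius $r_1$. The iterates of the origin are holomorphic in $x$, are real for real $x$, and converge uniformly.
\end{proof}

We first solve the matching problem with no relation imposed between $a$ and $t$.

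\begin{lemma}\label{match}
There are uniformly analytic maps $u(a,t)\in C(\Omega)$ and $h(a,t)\in\mathcal X$, vanishing for $a=0$, such that $u$ solves (\ref{curv}) in the interior of $\Omega$ and $u=N_p$ on each band. For each $j$ the map $u$ is also analytic into the intrinsic space $C^j(\Omega_{17/2})$, with the same radius and a bound depending only on $j$.
\end{lemma}
\begin{proof}
For $\varphi\in C(\partial\Omega)$ let $P\varphi$ be the solution of $(2-D)v=0$ with boundary values $\varphi$. For $g\in C(\Omega)$ let $Gg$ be the solution of $(2-D)v=g$ with zero boundary values. By the maximum principle $\|P\|\le1$ and $\|G\|\le\frac12$ for supremum norms. The annuli $\{7\le y\le9\}$ are all isometric. The interior gradient estimate \cite{GT} on these annuli bounds the $C^1$-norm on $\{y=8\}$, and hence the norm in $\mathcal W$. For an absolute constant $C_0$ we obtain
\begin{equation}\label{smooth}
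\|(P\varphi)|_8\|_{\mathcal W}\le C_0\sup|\varphi|,\qquad \|(Gg)|_8\|_{\mathcal W}\le C_0\sup|g|.
\end{equation}

Set $Q(u)=e^{2u}-1-2u$ and $V=P(N|_9)-GQ(u)$, and define
\[
F(a,t;u,h)=(u-V,\ N|_8-V|_8)\in C(\Omega)\times\mathcal W.
\]
By Lemma \ref{band} and (\ref{smooth}) the map $F$ is uniformly analytic, and $F(0,t;0,0)=0$. Define an operator $M$ on $\mathcal W$ by $M(\cL h|_8)=P(\cL h|_9)|_8$. By (\ref{lin}) the derivative of $F$ in $(u,h)$ at the origin is
\[
(u,h)\mapsto\bigl(u-P(\cL h|_9),\ (I-M)(\cL h|_8)\bigr).
\]
From (\ref{decay}) and (\ref{smooth}) we have $\sup|M\varphi|\le\frac89\sup|\varphi|$ and $\|M\varphi\|_{\mathcal W}\le C_0\sup|\varphi|$. Thus $\|M^j\|\le C_0(8/9)^{j-1}$ on $\mathcal W$ for $j\ge1$, and $\|(I-M)^{-1}\|\le1+9C_0$. The derivative has an inverse with an absolute bound. Lemma \ref{ift} provides $u$ and $h$, and they vanish for $a=0$ by uniqueness. We reduce the radius so that $\|h\|\le\frac14$.

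The equation $u=V$ shows that $u$ is a smooth solution of (\ref{curv}) in the interior of $\Omega$ with $u|_9=N|_9$. The second equation gives $u|_8=N|_8$. For real parameters the difference $v=u-N_p$ satisfies $Dv=cv$ on a band, for a positive function $c$, and vanishes on the boundary. Therefore $v=0$.

The holomorphic extension of $u$ is bounded and also satisfies (\ref{curv}). Interior elliptic estimates on discs of a fixed radius in the universal cover bound its derivatives on $\Omega_{17/2}$. Cauchy's formula transfers the bounds to the Taylor coefficients and gives the last statement.
\end{proof}

It remains to choose $a$ so that the metrics at the two ends of each collar continue to one another.

\begin{theorem}\label{main}
There is an absolute $r>0$ such that for $\|\tau\|<r$ the following hold, with $u$ and $h$ evaluated at $t$ and $a_k=(\ell_k/2\pi)^2$.
\begin{enumerate}
\item The metric $ds_{hyp}^2$ is $e^{2u}ds^2$ on $\Omega$. It is given by (\ref{collar}) on each entire collar and on each remaining cusp region $\{y\ge8\}$.
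\item For $t_k\ne0$ the lengths satisfy
\begin{equation}\label{close}
L_k=\frac{2\pi^2}{\ell_k}+\beta_k(a,t).
\end{equation}
\item The quantities $\ell$, $u$ and $h$ are given by uniformly analytic functions of $(\tau,t)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For the moment regard $\ell$ as an unknown. Lemma \ref{ift} applies to the system
\begin{equation}\label{close2}
\ell_k\bigl(1-\tau_k\beta_k(\ell^2/4\pi^2,t)\bigr)=2\pi^2\tau_k,\qquad k=1,\dots,n,
\end{equation}
and gives a uniformly analytic solution $\ell(\tau,t)$. By substitution $u$ and $h$ are uniformly analytic in $(\tau,t)$. Now set $\tau_k=1/L_k$. For $t_k=0$ we have $\ell_k=0$. Otherwise $\ell_k>0$ and (\ref{close}) holds. We show that these conditions alone imply the first statement and that the $\ell_k$ are the geodesic lengths.

Consider a collar with ends $p$ and $q$. The functions $H_p$ and $H_q$ are defined on the entire collar, and
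\[
J_p=J_q=1+zf_p'(z)+wf_q'(w),\qquad Z_pZ_q=t_ke^{\beta_k}.
\]
By (\ref{close}) we have $Y_p+Y_q=L_k-\beta_k=\pi/\lambda_k$. Since $\|h\|\le\frac14$, both $Y_p$ and $Y_q$ are positive and $|J_p-1|\le\frac12$. Hence $0<\lambda_kY_p<\pi$, and (\ref{collar}) defines a smooth metric of curvature $-1$ on the collar. The expressions for $p$ and $q$ coincide, since $\sin\lambda_kY_p=\sin\lambda_kY_q$. On a remaining cusp region (\ref{collar}) has curvature $-1$ and is comparable to $ds^2$.

By Lemma \ref{match} these metrics agree with $e^{2u}ds^2$ on the bands. They combine to a complete conformal metric of curvature $-1$, which is necessarily $ds_{hyp}^2$. Since $\partial_yY_p=\Re J_p>0$, the set $\{\lambda_kY_p=\pi/2\}$ is a simple closed curve. By (\ref{collar}) it is a geodesic of length $2\pi\lambda_k=\ell_k$.
\end{proof}

{\bf Comparison to the log-smooth expansion.} Set $\Theta=\pi\tau_ky$. The hyperbolic metric of the annulus $\{|t_k|<|z|<1\}$ is $ds_t^2=e^{2\sigma(\Theta^2)}ds^2$. From (\ref{collar}) and (\ref{close2}) we have on the collar
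\begin{equation}\label{ratio}
\log\frac{ds_{hyp}}{ds_t}=\log|J_p|-\log\Bigl(1-\frac{\Re H_p}{y}\Bigr)+\sigma(\kappa^2\Theta^2)-\sigma(\Theta^2),
\end{equation}
for $\kappa=(1-\Re H_p/y)/(1-\tau_k\beta_k)$. The regions $\{\Theta\le2\pi/3\}$ for the two ends cover the collar. On such a region the Melrose-Zhu resolution has boundary defining functions $\Theta$ and $1/y$. The quantities $\tau_k=\Theta/\pi y$, $z$, $w$ and $t_k$ are smooth functions of $\Theta$, $1/y$ and the angles, up to the boundary. By Theorem \ref{main} the same is true of (\ref{ratio}). Thus the conformal factor is $C^\infty$ on the resolution, and the coefficients of all logarithmic terms vanish. Lemma \ref{moduli} below extends the conclusion to varying $R$.

\section{Eisenstein series and the coefficients}

Let $E_p=E_p(\zeta;2)$ be the Eisenstein series for the cusp $p$, extended by zero to the other components of $R$. It satisfies $DE_p=2E_p$, and at a cusp $q$ it has the form
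\[
E_p=\delta_{pq}(\Im\zeta)^2+\phi_{pq}(\Im\zeta)^{-1}+O(e^{-y}).
\]
The scattering matrix $(\phi_{pq})$ is symmetric, with nonnegative entries and positive diagonal \cite[Chap. 3]{Iw}. Set $\cE_k=E_{p_k}+E_{q_k}$. Let $\Phi_{jk}$ be the sum of the $\phi_{pq}$ for $p$ in the $j^{th}$ pair and $q$ in the $k^{th}$ pair. By Lemma \ref{band} and the maximum principle, the decaying part of $\cE_k$ at a cusp $p$ is $\cL e_{k,p}$ for a unique holomorphic function $e_{k,p}$ with real constant term. In particular $e_{j,p_k}(0)+e_{j,q_k}(0)=2\pi\Phi_{jk}$.

Put $t=0$ in Lemma \ref{match} and write $[\ ]_m$ for the homogeneous part of degree $m$ in $a$. The function $[N_p]_m$ is defined on all of $\{y\ge8\}$ and extends $u_m=[u]_m$ to $R$. From (\ref{curv}) and (\ref{N}) we have
\begin{equation}\label{rec}
\begin{aligned}
(D-2)u_m&=[e^{2u}-1-2u]_m&&\mbox{on }R,\\
u_m&=[\sigma(a_k(y-b_p)^2)]_m+o(1)&&\mbox{at a cusp $p$ of the $k^{th}$ pair},
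\end{aligned}
\end{equation}
and $u_m=o(1)$ at an unpaired cusp. The right hand sides involve only the parts of $u$ and $h$ of degree less than $m$. By the maximum principle the conditions determine $u_m$. The relation $u_m=[N_p]_m$ then determines $\cL[h_p]_m$, and so $[h_p]_m$. For $a=\ell^2/4\pi^2$ the first step of the recursion gives
\begin{equation}\label{first}
u_1=\frac16\sum_k\ell_k^2\cE_k,\qquad [h_p]_1=\frac16\sum_k\ell_k^2e_{k,p},\qquad [\beta_k]_1=\frac\pi3\sum_j\Phi_{jk}\ell_j^2.
\end{equation}
The second gives $u_2$ as the solution of $(D-2)u_2=2u_1^2$ with $u_2=\frac1{180}a_k^2y^4-\frac13a_k[b_p]_1\,y+o(1)$ at the cusps.

\begin{theorem}\label{terms}
For $\|\tau\|$ less than an absolute constant the following expansions hold. The remainders for functions are bounded in each intrinsic $C^j$-norm, and all constants depend at most on $j$.
\begin{enumerate}
\item On $\Omega_{17/2}$ we have $\log(ds_{hyp}/ds)=u_1+u_2+O(\|\ell\|^6)$.
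\item On the part $\{17/2\le y\le2L_k/3\}$ of the $k^{th}$ collar, with $h$ replaced by $[h]_1$,
\[
\log\frac{ds_{hyp}}{ds_t}=\cL h_p+\tau_k(1-\Theta\cot\Theta)\Bigl(\beta_k-\frac{\pi b_p}{\Theta}\Bigr)+O(\|\tau\|^4).
\]
\item The lengths satisfy
\[
\ell_k=2\pi^2\tau_k+\frac{8\pi^7}{3}\tau_k^2\Bigl(\sum_j\Phi_{jk}\tau_j^2+O(\|\tau\|^4)\Bigr).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
By (\ref{close2}) the norms $\|\ell\|$ and $\|\tau\|$ are comparable. Replacing $t$ by zero changes $u$ and $h$ by $O(\|t\|)$, which is $O(\|\tau\|^6)$. The first statement now follows from Lemma \ref{match}, and the third from (\ref{close2}) and (\ref{first}).

For the second statement, intrinsic derivatives are measured by the fields $y\partial_y$ and $y\partial_\theta$. The functions $zH_p'$ and $H_p/y$ are $O(\|\tau\|^2)$, together with all such derivatives. The part of (\ref{ratio}) linear in $h$ is
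\[
\cL H_p+(1-\Theta\cot\Theta)(\tau_k\beta_k-\Re H_p/y),
\]
and the remainder is $O(\|\tau\|^4)$. The terms containing $f_q(w)$ are $O(\|\tau\|^4)$, since $|w|\le|t_k|^{1/3}$. The same bound holds for $(1-\Theta\cot\Theta)\Re f_p/y$, since the first factor is $O(\tau_k^2y^2)$ and $f_p$ is $O(\|\tau\|^2e^{-y})$. Finally $1/y=\pi\tau_k/\Theta$ and $h-[h]_1=O(\|\tau\|^4)$.
\end{proof}

{\bf Comparison to grafting and to cone metrics.} The terms of order two in Theorem \ref{terms} are those of \cite{OW}. On $\Omega_{17/2}$ there is no term of order three. At the middle of a collar $\log(ds_{hyp}/ds_t)$ is $\tau_k\beta_k+O(\|\tau\|^4)$, while the melded Eisenstein series of \cite{OW} give $2\tau_k\beta_k+O(\|\tau\|^4)$. The cubic remainder of \cite{OW} is therefore attained there. For $t=0$ and $a_k=-\alpha_k^2$, formula (\ref{collar}) describes a cone point of angle $2\pi\alpha_k$. Thus $\sum u_m$ is the continuation of Judge's family of cone metrics to the imaginary angles $i\ell_k$.

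We next consider the terms containing $t$ and $\bar t$. For an analytic function of $(\tau,t)$, a superscript $0$ denotes the result of setting $t=\bar t=0$ with $\tau$ fixed.

\begin{theorem}\label{small}
Let $R$ have a single pair $(p,q)$, and omit the index of the pair. For all but finitely many values of $\arg t$, the function $u$ of Theorem \ref{main} is not real analytic in $\tau$ at $\tau=0$. Furthermore
\[
\ell-\ell^0(\tau)=\frac{32\pi^8}{9}\,\tau^4\,\Re\bigl(e_p'(0)e_q'(0)\,t\bigr)+O(\tau^5|t|).
\]
\end{theorem}
\begin{proof}
Let a dot denote the coefficient of $\ell^2$ in a series in $(\ell^2,t,\bar t)$. Then $(D-2)\dot u(t)=0$, and by (\ref{lin}) we have on the band at $p$
\begin{equation}\label{udot}
\dot u(t)=\frac{y^2}{24\pi^2}+\cL\bigl(\dot h_p(z;t)-\dot f_q(t/z;t)\bigr).
\end{equation}
For $m\ge1$ the functions $(1/y+m)e^{-my}$ and $(1/y-m)e^{my}$ have Wronskian $-2m^3$. It follows that $\cL H$ on a band determines all the nonconstant Laurent coefficients of $H$.

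Suppose $\dot u$ is independent of $t$. Then (\ref{udot}) gives $\dot f_q(\,\cdot\,;t)=0$ for $t\ne0$, and by continuity $e_q$ is constant. By real analyticity the lift of $\cE$ to $\mathbb H$, with $q$ at infinity, is a nonconstant function of $\Im\zeta$ alone. Such a function is not invariant by a transformation moving infinity, a contradiction.

The coefficient of $\tau^2$ in $u$ is $4\pi^4\dot u(t)$, and so the series $u-u^0$ is nonzero. Select the terms of least degree in $(t,\bar t)$, and among these the terms of least degree in $\tau$. We find $u-u^0=|t|^m\tau^j(T(\arg t)+o(1))$, for $m\ge1$ and a nonzero trigonometric polynomial $T$ with coefficients in $C(\Omega)$. Along a ray with $T\ne0$ the difference is nonzero and vanishes to infinite order in $\tau$. The first statement follows.

For the second statement apply Green's formula on $\Omega_{17/2}$. The sum over the cusps of the integrals $\oint(\cE\,\partial_y\dot u-\dot u\,\partial_y\cE)\,d\theta$ vanishes. At an unpaired cusp both functions have only decaying modes and the integral is zero. The Wronskian of $y^2$ and $1/y$ is $-3$, and $\dot h_q=\frac16e_q+O(|t|)$. By (\ref{udot}) the integral at $p$ is
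\[
-\frac{3}{2\pi}\Bigl(\dot b_p-\frac16e_p(0)\Bigr)+\frac\pi3\Re\bigl(e_p'(0)e_q'(0)t\bigr)+O(|t|^2).
\]
Adding the integral at $q$ gives $\dot\beta(t)=\frac\pi3\Phi+\frac{4\pi^2}{9}\Re(e_p'(0)e_q'(0)t)+O(|t|^2)$. By (\ref{close2}) the series $\ell-2\pi^2\tau-8\pi^6\tau^4\dot\beta(t)$ is divisible by $\tau^5$. The formula follows.
\end{proof}

For an example take $R=\mathbb H/\Gamma_0(4)$ and pair the cusps $\infty$ and $0$, with coordinates exchanged by $\zeta\mapsto-1/(4\zeta)$. The surfaces $R_t$ are punctured tori. For the Euler function $\varphi$, the M\"obius function $\mu$ and $\zeta_3=\sum m^{-3}$, the Fourier expansion \cite[Chap. 3]{Iw} gives
\[
\Phi=\pi\sum_{c\ \mathrm{even}}\frac{\varphi(c)}{c^4}=\frac{6\zeta_3}{\pi^3},\qquad e_p'(0)=e_q'(0)=2\pi^2\sum_{c\ \mathrm{odd}}\frac{\mu(c)}{(2c)^4}=\frac{12}{\pi^2}.
\]
Thus $\ell^0=2\pi^2\tau+16\pi^4\zeta_3\tau^4+O(\tau^6)$ and $\ell-\ell^0=512\pi^4\tau^4\,\Re t+O(\tau^5|t|)$. The asymptotic series for the length converges, and its sum is not the length.

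\section{The WP potential}

We now vary $R$. From here on constants may depend on $R$, and the pairing is assumed to define a connected noded surface. Choose smooth Beltrami differentials $\nu_j$, supported in the interior of $\Omega_7$, representing a basis for the tangent space of the Teichm\"uller space of $R$. The differential $\nu(s)=\sum s_j\nu_j$ defines a surface $R_s$. Plumbing with the cusp coordinates of $R$ gives a surface $R_{s,t}$. For small values, $(s,t)$ are holomorphic coordinates for a local manifold cover of $\Mbar$ \cite{Ms}, \cite[Sec. 2.4]{Wlhyp}; see also \cite{HK}. For $ds^2=\rho|dz|^2$ in a local coordinate, the metric $g_s=\rho|dz+\nu(s)d\bar z|^2$ is conformal for $R_s$.

\begin{lemma}\label{moduli}
There are analytic maps $u(s,a,t)$ and $h(s,a,t)$, extending those of Lemma \ref{match}, such that $e^{2u}g_s$ has curvature $-1$ and $u=N_p$ on the bands. Theorem \ref{main} holds for $R_{s,t}$, with $g_s$ in place of $ds^2$ and with $\ell,u,h$ analytic in $(s,\tau,t)$. For $\Phi(s)$ the matrix for $R_s$ and $a=\ell^2/4\pi^2$,
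\begin{equation}\label{betas}
\beta_k(s,a,0)=\beta_k(s,0,0)+\frac\pi3\sum_j\Phi_{jk}(s)\ell_j^2+O(\|\ell\|^4).
\end{equation}
\end{lemma}
\begin{proof}
Let $D_s$ and $K_s$ be the Laplacian and curvature of $g_s$. The curvature equation is $D_su=e^{2u}+K_s$. In the proof of Lemma \ref{match} replace $Q(u)$ by $e^{2u}-2u+K_s-(D_s-D)u$, and replace the space for $u$ by
\[
\mathcal U=C(\Omega)\cap C^1(\Omega_8)\cap C^{2,1/2}(\Omega_7).
\]
The operator $D_s-D$ is supported in the interior of $\Omega_7$. The new $Q$ is thus analytic in $(s,u)$ with values in $C(\Omega)\cap C^{0,1/2}(\Omega_8)$. By interior estimates $G$ maps this space boundedly to $\mathcal U$, and $P$ is also bounded with values in $\mathcal U$. The derivative of $F$ in $(u,h)$ at the origin is unchanged. The remaining steps of Lemma \ref{match} and Theorem \ref{main} apply as before.

For $a=t=0$ formula (\ref{collar}) shows that $Z_p$ is a cusp coordinate for $R_s$. At this parameter value, the first variation of $u$ in a direction $\dot a$ extends to $R_s$ and is an eigenfunction of the hyperbolic Laplacian with eigenvalue $2$. By (\ref{N}) it has the form $\frac16\dot a_kY_p^2+\dot b_p/Y_p+O(|z|)$ at a cusp, for $\dot b_p$ the variation of $b_p$. Formulas (\ref{first}) therefore hold for $u_1$ and $[\beta_k]_1$ with the Eisenstein series of $R_s$.
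\end{proof}

Define $\hat\tau_k=(L_k-\beta_k(s,0,0))^{-1}$. The change of variables from $(s,\tau)$ to $(s,\hat\tau)$ is analytic and invertible. We use the normalization $\langle\mu,\mu\rangle_{WP}=\int|\mu|^2dA$ for harmonic Beltrami differentials, and the K\"ahler form of a Hermitian metric $(g_{j\bar k})$ is $\frac i2\sum g_{j\bar k}\,ds_j\wedge d\bar s_k$. The potential below is a form of the Liouville action, which P. Zograf and L. Takhtajan showed to be a WP potential \cite{ZT}.

\begin{theorem}\label{wp}
For small $(s,t)$ with all $t_k\ne0$,
\[
\omega_{WP}=\omega_{WP}(R_s)+\frac i2\ddb\cK,\qquad \cK=\pi\sum_k\ell_k+\cK_1(s,\ell^2,t),
\]
where $\cK_1$ is analytic and $\cK_1(s,0,0)=0$. In particular $\cK$ is analytic in $(s,\hat\tau,t)$. The terms independent of $t,\bar t$ are determined by
\begin{equation}\label{moment}
\hat\tau_k^2\,\frac{\partial\cK^0}{\partial\hat\tau_k}=\frac{(\ell_k^0)^2}{2\pi},
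\end{equation}
and
\begin{equation}\label{K0}
\cK^0=2\pi^3\sum_k\hat\tau_k+\frac{4\pi^8}{3}\sum_{j,k}\Phi_{jk}(s)\,\hat\tau_j^2\hat\tau_k^2+O(\|\hat\tau\|^6).
\end{equation}
\end{theorem}
\begin{proof}
We express a potential as an integral over $R_{s,t}$, evaluate the contribution of the collars, and then compute the derivative in $L_k$. At an unpaired cusp, formula (\ref{N}) shows that $N_p$ and its derivatives in the parameters are $O(1/y)$. Derivatives involving $y$ or $\theta$ are $O(1/y^2)$. We refer to these as the cusp bounds.

{\bf The fiber integral.} For $\rho|dz|^2$ the fiber hyperbolic metric, let $\Xi=i\ddb\log\rho$ on the total space. We use Wolpert's formula \cite{Wlchern,Wlcusps}
\begin{equation}\label{push}
\int_{fiber}\Xi^2=4\,\omega_{WP},
\end{equation}
and recall why the cusps do not contribute. Restrict to a disc in the base with parameter $\varepsilon$, and lift $\partial_\varepsilon$ to be $\Xi$-orthogonal to the fibers. Let $c$ be the $\Xi$-square length of the lift and $\mu$ its $\bar\partial$-derivative along a fiber. A local calculation \cite{Sch} shows that $\mu$ is harmonic, $(2-D)c=2|\mu|^2$ and $\Xi^2=2c\,dA\wedge i\,d\varepsilon\wedge d\bar\varepsilon$. By the cusp bounds the lift is $\partial_\varepsilon+O(1)z\partial_z$, the differential $\mu$ is bounded and $\partial_yc=O(1/y^2)$. Hence $\mu$ represents the tangent vector and $\int c\,dA=\int|\mu|^2dA$, as required.

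Choose a smooth function $\psi(y)$, zero for $y\le7$ and equal to $\log y$ for $y\ge8$. Let $\hat g$ be $e^{2\psi}g_s$ in the paired cusp regions and $g_s$ elsewhere. The metric is $|dz/z|^2$ on the collars and so is defined on $R_{s,t}$. Let $\hat\Xi$, $\hat K$ and $d\hat A$ be its curvature form, curvature and area element. Write $ds_{hyp}^2=e^{2\hat u}\hat g$. Then
\[
\Xi^2-\hat\Xi^2=2i\ddb\bigl(\hat u(\Xi+\hat\Xi)\bigr).
\]
By the cusp bounds the coefficients of $\hat u(\Xi+\hat\Xi)$ and their derivatives are $O(1/y^2)$. Thus $\ddb$ commutes with the fiber integral, and
\[
\omega_{WP}=\frac14\int_{fiber}\hat\Xi^2+\frac i2\ddb I,\qquad I(s,t)=\int_{R_{s,t}}\hat u\,(e^{2\hat u}-\hat K)\,d\hat A.
\]
The form $\hat\Xi^2$ vanishes outside $\Omega_7$, where $\hat g$ is independent of the parameters. On $\Omega_7$ it depends only on $g_s$. The same argument applies to the unplumbed family $R_s$ with the metric $g_s$. It gives the same fiber integral and a potential $I_0(s)$. Consequently $\omega_{WP}-\omega_{WP}(R_s)=\frac i2\ddb(I-I_0)$.

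For $\Delta=\partial_y^2+\partial_\theta^2$ and $e^{2u}g_s$ the hyperbolic metric of $R_s$, the difference $I(s,0)-I_0(s)$ is the sum over the paired cusps of
\[
\int_{\{y\ge7\}}\bigl(u\Delta\psi-\psi\Delta u-\psi(2y^{-2}+\Delta\psi)\bigr)\,dy\,d\theta.
\]
The first two terms cancel by Green's formula and the last is independent of $s$. We may therefore take $\cK=I(s,t)-I(s,0)$.

{\bf The collar integrals.} The contribution of $\Omega$ to $I$ is analytic in $(s,a,t)$. On the remainder of a collar $\hat K=0$ and $\hat u=v(Y_p)+\log|J_p|$, for
\[
v(Y)=\log\frac{\lambda_k}{\sin\lambda_kY}=\sigma(a_kY^2)-\log Y,\qquad v''=e^{2v}=(v')^2+a_k.
\]
The functions $Y_p$ and $\log|J_p|$ are harmonic, and $|\nabla Y_p|=|J_p|$. It follows that $\hat ue^{2\hat u}d\hat A=d\alpha_p$ for
\[
\alpha_p=\bigl((v-1)v'+a_kY_p\bigr)*dY_p+\log|J_p|*dv-v*d\log|J_p|.
\]
From $Y_p+Y_q=\pi/\lambda_k$ we have $\alpha_p-\alpha_q=\pi\lambda_k*dY_p$. The outward flux of $dY_p$ at the end $q$ is $2\pi$. By Stokes' theorem the integral is thus $2\pi^2\lambda_k=\pi\ell_k$, plus the integral of $\alpha_p$ over the circle $\{y=9\}$ at $p$, plus the integral of $\alpha_q$ over the circle $\{y=9\}$ at $q$. The two circle integrals are analytic in $(a,t,h)$. For a cusp region the same primitive applies with $a_k=0$, and its integral over $\{y=c\}$ tends to zero with $1/c$. We conclude that $I-\pi\sum\ell_k$ is an analytic function of $(s,a,t)$, with value $I(s,0)$ at $a=t=0$. The first statement is proved.

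{\bf The derivative in $L_k$.} The area of $R_{s,t}$ is constant. After an integration by parts, $I$ is the area minus
\[
S=\int\bigl(|\nabla\hat u|^2+2\hat K\hat u+e^{2\hat u}\bigr)\,d\hat A.
\]
The curvature equation states that $\hat u$ is a critical point of $S$. Let $\eta(y)$ be a fixed bump function of integral one, translated to have support in $\{|y-L_k/2|\le1\}$. Replacing $dy^2$ by $(1+\delta\eta)^2dy^2$ in $\hat g$ increases $L_k$ by $\delta$, fixes $\arg t_k$ and keeps the collar flat. The variation of $\hat u$ does not contribute to the variation of $S$, since the cusp bounds exclude boundary terms. Therefore
\[
\frac{\partial\cK}{\partial L_k}=-\int\eta\,\bigl(e^{2\hat u}+\hat u_\theta^2-\hat u_y^2\bigr)\,dy\,d\theta.
\]
On the support of $\eta$ the functions $f_p(z)$, $f_q(w)$ and their derivatives in $(y,\theta)$ are $O(|t_k|^{1/2})$. The expression in parentheses is $v''-(v')^2+O(|t_k|^{1/2})$, and so $\partial\cK/\partial L_k=-\ell_k^2/2\pi+O(|t_k|^{1/2})$.

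The two sides of (\ref{moment}) are analytic in $\hat\tau$. We have shown that their difference is exponentially small along each ray in the positive orthant. The difference is therefore zero. By (\ref{close}) and (\ref{betas}),
\[
\frac{\partial\cK^0}{\partial\hat\tau_k}=2\pi^3+\frac{16\pi^8}{3}\hat\tau_k\Bigl(\sum_j\Phi_{jk}(s)\hat\tau_j^2+O(\|\hat\tau\|^4)\Bigr).
\]
Since $\cK^0$ vanishes for $\hat\tau=0$, integration gives (\ref{K0}).
\end{proof}

The TZ form for a cusp $p$ is $\int\mu\bar\nu E_p\,dA$. The cotangent line at $p$ has a canonical norm, for which the differential of a cusp coordinate has length one. By \cite{Wlcusps} the Chern form of the norm is $\frac43\omega_{TZ,p}$. Since $dZ_p=e^{b_p}dz$ at $p$, we have
\begin{equation}\label{tz}
\frac i2\ddb\,b_p=\frac{2\pi}{3}\,\omega_{TZ,p}.
\end{equation}
The formula applies to the unpaired cusps of $R_{s,t}$ and to all cusps of $R_s$.

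\begin{corollary}\label{metric}
In the frame $\{\partial_{s_j},\,t_k\partial_{t_k}\}$ the coefficients of the WP and TZ metrics are analytic in $(s,\hat\tau,t)$. On the common kernel of the forms $\partial\hat\tau_k$,
\begin{multline*}
\omega_{WP}=\omega_{WP}(R_s)+\frac{4\pi^4}{3}\sum_k\hat\tau_k^2(\omega_{TZ,p_k}+\omega_{TZ,q_k})\\
+\frac{4\pi^8}{3}\sum_{j,k}\hat\tau_j^2\hat\tau_k^2\,\frac i2\ddb\Phi_{jk}+O(\|\hat\tau\|^5).
\end{multline*}
In the transverse directions,
\begin{multline*}
\langle t_j\partial_{t_j},t_k\partial_{t_k}\rangle_{WP}=\delta_{jk}\Bigl(\pi^3\hat\tau_k^3+4\pi^8\hat\tau_k^4\bigl(\sum_i\Phi_{ik}\hat\tau_i^2+O(\|\hat\tau\|^4)\bigr)\Bigr)\\
+\frac{8\pi^8}{3}\hat\tau_j^3\hat\tau_k^3\bigl(\Phi_{jk}+O(\|\hat\tau\|^2)\bigr).
\end{multline*}
\end{corollary}
\begin{proof}
We have $t_k\partial_{t_k}\hat\tau_k=\frac12\hat\tau_k^2$ and $\partial_{s_j}\hat\tau_k=\hat\tau_k^2\,\partial_{s_j}\beta_k(s,0,0)$. The frame thus preserves analytic functions of $(s,\hat\tau,t)$, and the first statement follows from Theorem \ref{wp} and (\ref{tz}). On the common kernel $\ddb\hat\tau_k=\hat\tau_k^2\,\ddb\beta_k(s,0,0)$. The first expansion follows from (\ref{K0}) and (\ref{tz}).

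The principal terms of the second expansion come from differentiating the two sums in (\ref{K0}). Let $\mathcal R$ be the difference of $\cK$ and these sums. Each monomial of $\mathcal R$ has degree at least six in $\hat\tau$ or contains some $t_i$ or $\bar t_i$. For $j\ne k$ the equation for $\ell_j$ involves $\hat\tau_k$ only through $\ell^2$. It follows that $\partial\ell_j/\partial\hat\tau_k=2\pi^2\delta_{jk}$ and $\partial\cK/\partial\hat\tau_k=2\pi^3$ at $\hat\tau_k=0$. Hence no monomial of $\mathcal R$ has exponent one in a variable $\hat\tau_k$. Applying $t_j\partial_{t_j}$ and $\bar t_k\partial_{\bar t_k}$ to $\mathcal R$ therefore gives $O(\hat\tau_j^3\hat\tau_k^3\|\hat\tau\|^2)$ for $j\ne k$, and $O(\hat\tau_k^4\|\hat\tau\|^4)$ for $j=k$.
\end{proof}

The TZ term is the one found in \cite{OW}. The leading coefficient for $j\ne k$ is consistent with G. Riera's formula for the pairing of length gradients \cite{Ri}.

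\section{Fenchel-Nielsen coordinates}

Extend the $n$ short geodesics of $R_{s,t}$ to a pants decomposition. Let $x$ be the tuple of lengths and twists of the additional curves, measured from their values for $R$. Let $\vartheta_k$ be the twist at the $k^{th}$ short geodesic, multiplied by $2\pi/\ell_k$. We use the sign convention for which $\vartheta_k$ increases with $\arg t_k$. Set
\[
T_k=\exp(-2\pi^2/\ell_k+i\vartheta_k).
\]

\begin{theorem}\label{fn}
There are analytic functions $X$ and $B_k$ such that $x=X(s,\ell^2,t)$ and $T_k=t_k\exp B_k(s,\ell^2,t)$. Conversely, for all small $x$ and $\ell$ and all $\vartheta$, the surface with these Fenchel-Nielsen coordinates is $R_{s,t}$, for $(s,t)$ an analytic function of $(x,\ell^2,T)$.
\end{theorem}
\begin{proof}
We again begin with $(s,a,t)$ independent. Fix a cusp $p$ of the $k^{th}$ pair, write $\lambda=\lambda_k$, and set $\xi=-i\log Z_p$ on a lift of the band. For $\lambda>0$ the map $e^{\lambda\xi}$ is a local isometry from (\ref{collar}) to $\mathbb H$. The same holds for its M\"obius transform
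\[
\frac2\lambda\tanh\frac{\lambda\xi}{2}.
\]
Near a base point the last expression is analytic in $a_k$, and it equals $\xi$ for $a_k=0$. It is thus a local isometry for all small real $a_k$. Continue it to a developing map for $e^{2u}g_s$ on the component of $\Omega$ containing the band. Continuation along a path is governed by a linear differential equation, with coefficients analytic in the metric and its first derivatives. The holonomy of each loop is therefore analytic in $(s,a,t)$. For $a=t=0$ the holonomy group uniformizes the component of $R_s$.

The lengths of the additional curves are determined by traces of hyperbolic elements and so are analytic. A twist is the signed distance between the feet of two perpendiculars, each drawn to a neighboring pants curve or cusp. Consider the axis $(0,\infty)$ and a neighboring element with fixed points $c_\pm$, possibly equal. The foot is at height $(c_+c_-)^{1/2}$. The symmetric functions of $c_\pm$ are analytic in the matrix entries of an element not fixing infinity. Since the axis of an additional curve can be moved analytically to $(0,\infty)$, the twists of these curves are analytic. We obtain $X$, and $X(s,0,0)$ is the Fenchel-Nielsen coordinate of $R_s$.

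For the short geodesic we retain the above normalization at $p$. At the origin of the parameters a neighboring element does not fix infinity, and so its fixed points $c_\pm$ remain bounded. Transforming to the variable $e^{\lambda\xi}$ shows that the foot of the perpendicular has $\arg Z_p$ equal to
\[
\gamma_p=\frac1\lambda\Bigl(\operatorname{artanh}\frac{\lambda c_+}{2}+\operatorname{artanh}\frac{\lambda c_-}{2}\Bigr).
\]
The expression is even in $\lambda$ and symmetric in $c_\pm$, and hence is analytic in $(s,a,t)$. Now impose (\ref{close}). On the short geodesic $\arg Z_p$ is arc length divided by $\lambda$, and $\arg Z_p+\arg Z_q=\arg t_k$. Up to a constant and modulo $2\pi$ we find $\vartheta_k=\arg t_k-\gamma_p-\gamma_q$. Equation (\ref{close}) states that $|T_k|=|t_k|e^{\beta_k}$. Thus $B_k=\beta_k-i(\gamma_p+\gamma_q)$, up to an imaginary constant.

At the origin the differential of $(s,a,t)\mapsto(X,a,te^B)$ is block triangular with invertible diagonal blocks. The map has an analytic inverse. Given small $x$ and $\ell$ and any $\vartheta$, the inverse provides $(s,t)$ with $|t_k|e^{\beta_k}=e^{-2\pi^2/\ell_k}$. This is (\ref{close}). By the proof of Theorem \ref{main} the surface $R_{s,t}$ has the lengths $\ell_k$, and by the first part it has the remaining prescribed coordinates, up to Dehn twists.
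\end{proof}

The structure $\mathbb R_{an,\exp}$ is generated over the real field by the exponential function and the restrictions of real analytic functions to compact boxes. We consider the moduli space as a Zariski open subset of the projective variety $\Mbar$.

\begin{corollary}
For a pants decomposition and $c>0$, the Fenchel-Nielsen map from the box $\{0<\ell_i\le c,\ |\vartheta_i|\le c\}$ to the moduli space is definable in $\mathbb R_{an,\exp}$. There are finitely many local manifold covers, with images covering $\Mbar$, on which the WP and TZ metrics are definable in $\mathbb R_{an,\exp}$.
\end{corollary}
\begin{proof}
Near a point of the closed box with all lengths positive the map is real analytic. Near any other point it is described by Theorem \ref{fn} for the corresponding noded surface. There it is the composition of the definable map $(x,\ell,\vartheta)\mapsto(x,\ell^2,T)$, an analytic map, and the holomorphic map from a local manifold cover to $\Mbar$. The closed box is compact, and the first statement follows. The second follows from Corollary \ref{metric}, the definability of $\hat\tau$ as a function of $(s,t)$, and the compactness of $\Mbar$.
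\end{proof}

\end{document}
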